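\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\def\F{\mathbf{F}} \def\P{\mathbf{P}} \def\A{\mathbf{A}}
\def\Q{\mathbf{Q}} \def\Z{\mathbf{Z}} \def\C{\mathbf{C}}
\def\OO{\mathcal{O}} \def\cF{\mathcal{F}} \def\cR{\mathcal{R}} \def\cK{\mathcal{K}}
\DeclareMathOperator{\Br}{Br} \DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sha}{Sha} \DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Nm}{Nm} \DeclareMathOperator{\Fr}{Fr}

\title{Rational multisections of elliptic surfaces over $\overline{\F}_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $X\to\P^1$ be a nonisotrivial genus one fibration over $\overline{\F}_p$ without multiple fibers. We prove that $X$ has a rational multisection if its index is prime to $p$, and also, for any index, if $p$ is odd and its Jacobian surface is ordinary. The geometric genus of $X$ is arbitrary. For nonisotrivial fibrations of index prime to $p$, we deduce that rational curves are Zariski dense exactly when the base orbifold has positive Euler characteristic. The multisections come from Heegner points over dihedral covers of the line by itself. A monodromy theorem lets us prescribe the cohomology classes of these points modulo a prime.
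\end{abstract}

\tableofcontents

\section{Introduction}

Let $k=\overline{\F}_p$. This article concerns the rational curves on an elliptic surface over $k$ which has no section.

\subsection{Rational curves on elliptic surfaces}

By a \emph{genus one fibration} we mean a relatively minimal morphism $X\to B$ from a smooth projective surface to a smooth projective curve, whose generic fiber is smooth and geometrically connected of genus one. It is \emph{nonisotrivial} if its $j$-invariant is not constant. A \emph{multisection} is an irreducible curve in $X$ which dominates $B$, and the \emph{index} is the greatest common divisor of the degrees of the multisections. We write $J\to B$ for the Jacobian fibration.

Suppose that $B=\P^1$ and that there are no multiple fibers. If $p_g(X)=0$, then $X$ is rational. If $p_g(X)=1$, then $X$ is a K3 surface, and the theorem of Bogomolov and Mumford \cite{MM} supplies a rational multisection. This fact underlies the work of Bogomolov--Tschinkel on potential density \cite{BT00}, and rational multisections are also the main tool in Zou's recent work on supersingular K3 surfaces \cite{Zou}.

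When $p_g(X)\geq 2$, the expected dimension of the space of rational multisections of degree $d$ is $-1-d(p_g-1)$. Over $\C$ this count reflects the truth. Ulmer \cite{Ulmer17} proved that on a very general such surface with a section, the section is the only rational multisection. Over $k$ one expects more curves. For instance, Bogomolov--Tschinkel \cite{BT05} found a rational curve through every $k$-point of a Kummer surface. So it is reasonable to ask:

\begin{question}\label{Q}
Let $X\to\P^1$ be a nonisotrivial genus one fibration over $k$ without multiple fibers. Does $X$ have a rational multisection?
\end{question}

Let $K=k(t)$, and let $E/K$ be the generic fiber of $J$. The surfaces in Question \ref{Q} with Jacobian $J$ are classified by the Tate--Shafarevich group $\Sha(E/K)$. The question asks whether each element of this group dies in a finite extension of $K$ which is again a rational function field.

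\subsection{The main theorems}

We call $J$ \emph{ordinary} if Frobenius acts bijectively on $H^2(J,\OO_J)$.

\begin{thm}\label{ThmMain}
Let $X\to\P^1$ be a nonisotrivial genus one fibration over $k$ without multiple fibers. Assume one of the following:
\begin{enumerate}
\item The index of $X$ is prime to $p$.
\item The prime $p$ is odd and $J$ is ordinary.
\end{enumerate}
Then $X$ has a rational multisection. In fact its rational multisections are Zariski dense.
\end{thm}

For index prime to $p$ this leads to a classification, in which multiple fibers are allowed.

\begin{thm}\label{ThmOrbifold}
Let $X\to B$ be a nonisotrivial genus one fibration over $k$ of index prime to $p$. Let $m_1,\dots,m_r$ be the multiplicities of its multiple fibers. The following are equivalent:
\begin{enumerate}
\item The rational curves on $X$ are Zariski dense.
\item $X$ has a rational multisection.
\item $B\cong\P^1$ and $\sum_i(1-1/m_i)<2$.
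\end{enumerate}
\end{thm}

\begin{rmk}
We do not answer Question \ref{Q} in full. The case left open is that of index divisible by $p$, when $p=2$ or $J$ is not ordinary. For non-ordinary $J$ the group $\Sha(E/K)[p]$ can contain a copy of the additive group of $k$, as it does for the surfaces in \cite{Zou}. Our method, which works with lattices of finite rank, does not reach those classes.
\end{rmk}

\subsection{Relation to the Tate conjecture and to earlier work}

Ulmer \cite{Ulmer07} showed that a nonisotrivial elliptic curve over $\F_q(t)$ has unbounded analytic rank over rational extensions. Granting the Tate conjecture, this gives many rational curves on $J$. It says nothing about the torsor $X$. To split $X$ we need a point of $E$ whose Kummer class is prescribed. The only case of the Tate conjecture that we use is that of a simple zero of the $L$-function of a dihedral twist. This follows from Qiu's Gross--Zagier formula over function fields \cite{Qiu}.

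The idea of splitting a genus one curve by Heegner points over dihedral fields is due to \c{C}iperiani--Wiles \cite{CW}, who built on Kolyvagin's work to find solvable points over $\Q$. They are free to ramify at many auxiliary primes. A Galois cover of the line by itself has at most three branch points, so that freedom is not available here. We replace it by moving the branch points. The congruence we exploit is a form of visibility in the sense of Cremona--Mazur \cite{CM}, and our treatment of monodromy follows the methods of Katz \cite{Katz90,Katz02}.

\subsection{Strategy of proof}

It is enough to kill a class $\alpha\in\Sha(E/K)=\Br(J)$ of prime order $\ell$. Lift it to $v\in H^2(J,\mu_\ell)$. We want a cover $\P^1\to\P^1$ such that, on the resulting elliptic surface $Y$, the pullback of $v$ is the class of a divisor.

We take a dihedral cover of degree divisible by $\ell$. In \S\ref{sec:basechange} we show that the pullback of $v$ is a norm. It is then congruent modulo $\ell$ to a vector $\nu$ in the part of $H^2(Y,\Z_\ell(1))$ on which the dihedral group acts through its faithful two-dimensional representations. There is no reason for $\nu$ to be algebraic.

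In \S\ref{sec:monodromy} we move the cover by the affine group of the line. Up to classes of fiber components, $\nu$ lies in an orthogonal local system $V$ of odd rank, and we show that the monodromy of $V$ is open. For $\ell=p$ this depends on D'Addezio's parabolicity theorem.

A general rotation of a space of odd dimension has a single axis. By the Chebotarev theorem we can choose the cover so that the axis of Frobenius passes very close to $\nu$. In \S\ref{sec:heegner} we use the Gross--Zagier formula to see that this axis is spanned by divisor classes, and that completes the proof.

\section{Elliptic surfaces under base change}\label{sec:basechange}

In this section $J\to\P^1$ is a nonisotrivial genus one fibration over $k$ with a section. Its generic fiber is $E/K$, and $\Phi$ is the class of a fiber. We have $H^1(J,\OO_J)=0$, and $\Pic J$ is free of finite rank \cite{SS}. A \emph{rational cover} is a finite separable morphism $\P^1\to\P^1$. The \emph{base change} of $J$ along such a cover means the relatively minimal regular model of the pullback.

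\subsection{Torsors and Brauer classes}

There is an isomorphism $H^1(K,E)\cong\Br(E)$, compatible with finite extensions of $K$, which carries $\Sha(E/K)$ onto $\Br(J)$ \cite[\S\S4--5]{Gro}. The special fiber of the minimal model of a torsor is a multiple of a fiber in Kodaira's list \cite[Theorem 6.6]{LLR}. In particular, a torsor lies in $\Sha(E/K)$ exactly when its minimal model has no multiple fibers.

For a prime $\ell$ we have the Kummer sequence
\begin{equation}\label{EqKummer}
0\to(\Pic J)/\ell\to H^2(J,\mu_\ell)\to\Br(J)[\ell]\to0,
\end{equation}
where we use flat cohomology if $\ell=p$. Put $H_\ell(J)=H^2(J,\Z_\ell(1))$.

\begin{lm}\label{LemLattice}
Assume that $\ell\neq p$ or that $J$ is ordinary. Then $H_\ell(J)$ is a free $\Z_\ell$-module of finite rank, and it is unimodular under the cup product. Its reduction modulo $\ell$ is $H^2(J,\mu_\ell)$, and $\Pic J\otimes\Z_\ell$ is a saturated submodule.
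\end{lm}

\begin{proof}
The quotient of $H_\ell(J)$ by $\Pic J\otimes\Z_\ell$ is the Tate module of $\Br(J)$, which is torsion-free. So $H_\ell(J)$ is torsion-free and the last assertion holds. If $\ell\neq p$, then $H^1(J,\mu_\ell)=0$. Poincar\'e duality then gives $H^3(J,\Z_\ell(1))=0$ and the remaining assertions.

Let $\ell=p$. Frobenius is bijective on every $H^j(J,\OO_J)$, so the sheaf $B\Omega^1$ of exact forms has no cohomology. Neither does its Serre dual $B\Omega^2$. Thus $J$ is ordinary in the sense of \cite[\S7]{BK} and \cite[IV.4]{IR}. By those references
\[
H^n_{\rm crys}(J/W)=\bigoplus_{i+j=n}H^j(J,W\Omega^i_{\log})\otimes_{\Z_p}W,
\]
and Frobenius acts on $H^j(J,W\Omega^i_{\log})$ by $p^i$. For $n=2$ the middle summand is $H_p(J)\otimes W$. The summand with $i=0$ is torsion-free because $H^1(J,\Z/p)=0$. The summand with $i=2$ is torsion-free because $W\Omega^2$ is.

Since $b_1(J)=0$, crystalline duality shows that $H^2_{\rm crys}$ is unimodular and $H^3_{\rm crys}=0$. The middle summand is orthogonal to the other two, so it is unimodular. Finally $H^3(J,\Z_p(1))=H^2(J,W\Omega^1_{\log})=0$, whence $H_p(J)/p=H^2(J,\mu_p)$.
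\end{proof}

\subsection{Norms from a cyclic cover}

\begin{lm}\label{LemNorm}
Let $S\to\P^1$ be the rational cover $u\mapsto u^\ell$ if $\ell\neq p$, or $u\mapsto u^p-u$ if $\ell=p$. Let $Z\cong\Z/\ell$ be its Galois group. Assume that $J$ has smooth fibers over the branch points, and let $\pi\colon Y=J\times_{\P^1}S\to J$. If $\ell=p$, assume that $J$ and $Y$ are ordinary.

For every $v\in H^2(J,\mu_\ell)$ with $v\cdot\Phi=0$, there exists $x\in H_\ell(Y)$ such that
\[
\pi^*v\equiv\sum_{z\in Z}zx\pmod\ell.
\]
\end{lm}

\begin{proof}
We claim that the kernel of $\pi^*$ on $H^2(J,\mu_\ell)$ is contained in the span of $\Phi$. Let $B^\circ\subset\P^1$ be the complement of the branch points, and let $S^\circ,J^\circ,Y^\circ$ be its preimages. The group $\Pic Y^\circ$ is the quotient of $\Pic Y$ by the class of a fiber. It is torsion-free, because a fiber meets the section once. Also $\OO(Y^\circ)=\OO(S^\circ)$. Therefore
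\[
H^i(S^\circ,\mu_\ell)\cong H^i(Y^\circ,\mu_\ell),\qquad i=0,1.
\]
Compare the Hochschild--Serre spectral sequences of the \'etale $Z$-covers $S^\circ\to B^\circ$ and $Y^\circ\to J^\circ$. We find that the kernel of $H^2(J^\circ,\mu_\ell)\to H^2(Y^\circ,\mu_\ell)$ comes from $H^2(B^\circ,\mu_\ell)$, which is zero.

So a class killed by $\pi^*$ vanishes on $J^\circ$. Since $\Br(J)$ injects into $\Br(J^\circ)$, it is the class of a divisor. That divisor is divisible by $\ell$ in $\Pic J^\circ=(\Pic J)/\Z\Phi$. This proves the claim.

By Lemma \ref{LemLattice}, $\pi^*$ has an adjoint $\pi_*\colon H_\ell(Y)\to H_\ell(J)$. Its image modulo $\ell$ is the orthogonal complement of the kernel just considered, so it contains $v$. After inverting $\ell$ the map $\pi_*$ is the usual pushforward, so $\pi^*\pi_*=\sum_{z\in Z}z$. Any $x$ with $\pi_*x\equiv v$ has the required property.
\end{proof}

\subsection{Ordinary surfaces, and adjustment of the conductor}

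Let $\omega\cong\OO(d)$ be the Hodge bundle of $J\to\P^1$, so that $d>0$. Let $h\in H^0(\omega^{p-1})$ be the Hasse invariant. It is nonzero exactly at the ordinary and the multiplicative fibers, and hence at all but finitely many points. We have $H^2(J,\OO_J)=H^1(\P^1,\omega^{-1})$, with Frobenius induced by $x\mapsto hx^p$.

\begin{lm}\label{LemOrdinary}
Suppose that $p$ is odd and $J$ is ordinary. The base change of $J$ along each of the following rational covers is ordinary:
\begin{enumerate}
\item The double cover branched at $b$ and at a general point $a$, where either $h(b)\neq0$ or $b$ is a pole of the $j$-invariant.
\item The cover $u^p-u=t$, if $h(\infty)\neq0$.
\end{enumerate}
\end{lm}

\begin{proof}
If $h(b)\neq0$, the exact sequence
\[
0\to\omega^{-1}|_b\to H^1(\omega^{-1}(-b))\to H^1(\omega^{-1})\to0
\]
shows that Frobenius is bijective on $H^1(\omega^{-1}(-b))$.

(1) Let $s_a,s_b$ be linear forms vanishing at $a,b$. First suppose $h(b)\neq0$. The fibers at $a$ and $b$ are semistable, so $\omega$ and $h$ commute with the base change. The new summand of $H^2(\OO)$ is $H^1(\omega^{-1}(-1))$, with Frobenius $x\mapsto(s_as_b)^{(p-1)/2}hx^p$. When $s_a=s_b$, multiplication by $s_b$ identifies this operator with Frobenius on $H^1(\omega^{-1}(-b))$. Bijectivity is an open condition, so it holds for general $a$.

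Otherwise the fiber at $b$ has type ${\rm I}_n^*$, and $J$ has a minimal equation
\[
y^2=x^3+s_ba_2x^2+s_b^2a_4x+s_b^3a_6.
\]
Here $h=s_b^{(p-1)/2}h_0$, where $h_0$ is the Hasse invariant of $y^2=x^3+a_2x^2+a_4x+a_6$. The latter equation is minimal on the double cover given in homogeneous coordinates by $s_b=u_0^2$, $s_a=u_1^2$. So the base change has
\[
H^2(\OO)=u_0H^1(\P^1,\OO(-d))\oplus u_1H^1(\P^1,\OO(-d)).
\]
On the two summands Frobenius is $x\mapsto s_b^{(p-1)/2}h_0x^p$ and $x\mapsto s_a^{(p-1)/2}h_0x^p$. The first is bijective by hypothesis, and hence so is the second for general $a$.

(2) Filter the direct image of $\OO$ by degree in $u$. The graded pieces are $\OO$ and $p-1$ copies of $\OO(-\infty)$. Since $(xu^i)^p=x^p(u+t)^i$, Frobenius preserves the filtration and acts on the graded pieces in the usual way. Now tensor with $\omega^{-1}$ and apply the first paragraph.
\end{proof}

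\begin{lm}\label{LemPrepare}
After base change along a rational cover, we may assume:
\begin{itemize}
\item[$(*)$] The fiber of $J$ at $\infty$ is multiplicative, and $2N-1$ is a prime greater than $7$, where $N$ is the degree of the conductor of $E$.
\end{itemize}
If $p$ is odd and $J$ is ordinary, the cover can be chosen so that the base change is ordinary.
\end{lm}

\begin{proof}
At a pole of the $j$-invariant, $E$ acquires multiplicative reduction over a separable extension $k((u))$ of the local field $k((s))$, of degree at most $2$. If $p$ is odd, a cover as in Lemma \ref{LemOrdinary}(1) therefore produces a multiplicative fiber. If $p=2$, expand $s$ as a power series in $u$ and truncate it at high order. By Hensel's lemma, the resulting polynomial defines a rational cover with the same completion at $u=0$. So we may assume that there is a multiplicative fiber.

A rational double cover branched only at smooth fibers replaces $N$ by $2N$. One that is branched at exactly one multiplicative fiber, and at no other singular fiber, replaces $N$ by $2N-1$. Both kinds exist in every characteristic. For odd $p$, both can be chosen to preserve ordinarity, by Lemma \ref{LemOrdinary}(1).

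In $r$ steps we can thus reach any conductor degree $N'$ with $2^r(N-1)<N'\leq2^rN$. By the prime number theorem, $2N'-1$ is prime for one of these when $r$ is large. Finally we move a multiplicative fiber to $\infty$.
\end{proof}

\section{Monodromy of a family of dihedral covers}\label{sec:monodromy}

In this section $J$ satisfies $(*)$, and $n=2N-1$. We fix a prime $\ell$. If $\ell=p$, we assume that $p$ is odd and that $J$ is ordinary.

\subsection{The covers}

Put $m=\ell$ if $\ell$ is odd, and $m=4$ if $\ell=2$. Let $R$ be the projective line with coordinate $u$. The dihedral group $D=\langle\sigma,\tau\rangle$ of order $2m$ acts on $R$ as follows, where $\zeta$ is a primitive $m$th root of unity and $w$ is a coordinate on $R/D$:
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
 & $\sigma(u)$ & $\tau(u)$ & $w$\\
\hline
$\ell\neq p$ & $\zeta u$ & $1/u$ & $u^m/(u^m+1)^2$\\
$\ell=p$ & $u+1$ & $-u$ & $1/(u^p-u)^2$\\
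\hline
\end{tabular}
\end{center}
Each inertia group over $w=\infty$ is generated by a reflection. Let $Z\subset\langle\sigma\rangle$ be the subgroup of order $\ell$. Then $Z$ acts freely on the points over $w=\infty$. When $\ell=2$, so does $\langle Z,\tau\rangle$.

Put
\[
\Nm=\sum_{z\in Z}z,\qquad e=\Bigl(1-\frac{\Nm}{\ell}\Bigr)\frac{1+\tau}{2}\in\Q[D].
\]
The algebra $\Q[D]/(\Nm)$ is isomorphic to $M_2(F)$, where $F$ is the real subfield of the $m$th cyclotomic field. The element $e$ is an idempotent with $e\Q[D]e=F$. The embeddings of $F$ correspond to the representations $\rho_\chi$ of $D$ induced from the faithful characters $\chi$ of $\langle\sigma\rangle$, taken up to inversion. Note that $F_\ell=F\otimes\Q_\ell$ is a field.

Choose a finite field $\F_q$ over which $J$, the action of $D$ and the poles of $w$ are defined, and over which $E$ has split multiplicative reduction at $\infty$. Let $G$ be the group of affine maps $g(t)=at+b$. For $g\in G$ we have the rational cover
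\[
\pi_g=g^{-1}\circ w\colon R\to\P^1.
\]
Let $U\subset G$ be the dense open set where $J$ has smooth fibers over all the finite branch points of $\pi_g$. For $g\in U$, let $Y_g$ be the base change of $J$ along $\pi_g$.

The singularities of $J\times_{\P^1}R$ lie over the nodes of the fiber at $\infty$. \'Etale locally they have equation $xy=z^2$, uniformly in $g$. Blowing them up, we see that the $Y_g$ are the fibers of a smooth projective morphism $f\colon\mathcal{Y}\to U$. It comes with an action of $D$ and a $D$-invariant morphism $\mathcal{Y}\to J$.

\subsection{Monodromy away from $p$}

Let $\lambda\neq p$ be a prime for which $F_\lambda=F\otimes\Q_\lambda$ is a field. We take $\lambda=\ell$ if $\ell\neq p$. Otherwise we take a prime which is inert in the cyclic field $F$.

Call a class on $Y_g$ \emph{trivial} if it is a linear combination of the zero section and components of fibers. Let $V_\lambda$ be the image of $e$ on the orthogonal complement of the trivial classes in $R^2f_*\Q_\lambda(1)$. This is a lisse $F_\lambda$-sheaf on $U$, pure of weight $0$. Since $F$ acts by self-adjoint operators, the cup product is the trace of a nondegenerate symmetric $F_\lambda$-bilinear form.

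Let $\cF$ and $\cR_\chi$ be the middle extensions to $\P^1$ of $H^1(E,\overline{\Q}_\lambda)$ and of $\rho_\chi$. The Leray spectral sequence gives
\[
V_\lambda\otimes_{\Q_\lambda}\overline{\Q}_\lambda=\bigoplus_\chi V_\chi,\qquad (V_\chi)_g=H^1(\P^1_k,\cF\otimes g^*\cR_\chi)(1).
\]
Here the tensor product is again a middle extension. At finite points this holds because one factor is lisse. At $\infty$ it holds because inertia acts unipotently on one factor and through a finite group on the other.

The geometric monodromy group of $\cF$ is ${\rm SL}_2$, as it is semisimple and contains a nontrivial unipotent element. Consequently $\cF\otimes g^*\cR_\chi$ has no $H^0$ or $H^2$, for any $g\in G$.

We compute the rank of $V_\chi$. Since $R$ is rational, $\cR_\chi$ has no cohomology, so its conductor has degree $4$. On inertia at $\infty$, $g^*\cR_\chi$ is the sum of the trivial character and a ramified quadratic character, say of conductor $c$. The conductor of $\cF\otimes g^*\cR_\chi$ is then $1+2c$ at $\infty$, and has degree $2(N-1)+2(4-c)$ on $\A^1$. By the Grothendieck--Ogg--Shafarevich formula,
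\[
\operatorname{rank}V_\chi=(2N+7)-8=n.
\]

\begin{lm}\label{LemIrreducible}
The sheaves $V_\chi$ are geometrically irreducible and pairwise geometrically nonisomorphic.
\end{lm}

\begin{proof}
Let $Q$ be a power of $q$, and identify $\overline{\Q}_\lambda$ with $\C$. Let $\phi$ and $r_\chi$ be the trace functions of $\cF$ and $\cR_\chi$ on $\A^1(\F_Q)$. They are real-valued. Let $\delta=1$ if $\rho_\chi\cong\rho_{\chi'}$, and $\delta=0$ otherwise. Deligne's bounds \cite{Del} give
\[
\sum\phi=O(Q),\qquad \sum r_\chi=O(1),
\]
\[
\sum\phi^2=Q^2+O(Q^{3/2}),\qquad \sum r_\chi r_{\chi'}=\delta Q+O(Q^{1/2}).
\]
They also show that
\[
c_\chi(g)=\sum_{t\in\F_Q}\phi(t)r_\chi(g(t))
\]
is $O(Q)$, uniformly for $g\in G(\F_Q)$.

Write a superscript $0$ for a function minus its mean. Then $c_\chi(g)=\langle\phi^0,r_\chi^0\circ g\rangle+O(1)$. The group $G(\F_Q)$ has order $Q(Q-1)$ and is doubly transitive on $\F_Q$. It therefore acts irreducibly on the $(Q-1)$-dimensional space of functions of mean zero. By Schur orthogonality,
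\[
\sum_{g\in G(\F_Q)}\langle\phi^0,r_\chi^0\circ g\rangle\langle\phi^0,r_{\chi'}^0\circ g\rangle
=Q\,\langle\phi^0,\phi^0\rangle\langle r_\chi^0,r_{\chi'}^0\rangle=\delta Q^4+O(Q^{7/2}).
\]
The $O(Q)$ points outside $U$ contribute $O(Q^3)$. For $g\in U(\F_Q)$, the trace of Frobenius on $V_\chi$ is $-c_\chi(g)/Q+O(1/Q)$. Hence
\[
\sum_{g\in U(\F_Q)}\operatorname{Tr}(\Fr_g\mid V_\chi\otimes V_{\chi'})=\delta Q^2+O(Q^{3/2}).
\]
This holds for all $Q$. By the trace formula and purity, the geometric coinvariants of $V_\chi\otimes V_{\chi'}$ have dimension $\delta$. The $V_\chi$ are self-dual, and they are geometrically semisimple by \cite[3.4.1]{Del}. The lemma follows.
\end{proof}

\begin{lm}\label{LemNilpotent}
The Lie algebra of the geometric monodromy group of $V_\chi$ contains a nilpotent element with a Jordan block of size exactly $3$.
\end{lm}

\begin{proof}
We restrict to the line of translations $g(t)=t+b$, which meets $U$ in a dense open set $U_1$. Consider the sheaf $\cF(t)\otimes\cR_\chi(t+b)$ on $\P^1_t\times\A^1_b$. Let $\overline{\cK}$ be its first direct image on $\A^1_b$. Let $\cK$ be the first direct image with compact supports of its restriction to $\A^1_t\times\A^1_b$. The direct images in the other degrees vanish. We have $\overline{\cK}|_{U_1}=V_\chi(-1)|_{U_1}$, and there is an exact sequence
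\[
0\to\cF_\infty\otimes(\cR_\chi)_\infty\to\cK\to\overline{\cK}\to0,
\]
whose first term is geometrically constant.

By the K\"unneth formula,
\[
H^1_c(\A^1_k,\cK)=H^1_c(\A^1_k,\cF)\otimes H^1_c(\A^1_k,\cR_\chi).
\]
The two factors contain the stalks $\cF_\infty$ and $(\cR_\chi)_\infty$, which are lines of weight $0$. A constant sheaf on $\A^1_k$ has no $H^1_c$, so the weight $0$ occurs in $H^1_c(\A^1_k,\overline{\cK})$. It therefore occurs in $H^1_c(U_{1,k},V_\chi(-1))$, which surjects onto that space.

The sheaf $V_\chi(-1)$ is pure of weight $2$, so the $H^1$ of its middle extension to $\P^1$ is pure of weight $3$. The weight $0$ must thus occur in the inertia invariants at some point of $\P^1\smallsetminus U_1$. By \cite[1.8.4]{Del}, a Jordan block of size $i$ of the logarithm of local monodromy contributes the weight $3-i$ to its kernel. So there is a block of size $3$.
\end{proof}

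\begin{prop}\label{PropLambda}
The geometric monodromy group of $\bigoplus_\chi V_\chi$ has neutral component $\prod_\chi\SO(V_\chi)$.
\end{prop}

\begin{proof}
Let $H$ be the neutral component of the geometric monodromy group of a single $V_\chi$. The rank $n$ is prime. By Lemma \ref{LemIrreducible} and Clifford's theorem, $V_\chi$ is either irreducible under $H$ or a sum of characters of $H$. Lemma \ref{LemNilpotent} excludes the second case.

We use a theorem of Gabber \cite[Theorem 1.6]{Katz90}. It says that an irreducible semisimple Lie subalgebra of $\mathfrak{gl}_n$, with $n$ prime, is $\mathfrak{sl}_n$, $\mathfrak{so}_n$, $\mathfrak{sl}_2$ acting through ${\rm Sym}^{n-1}$, or $\mathfrak{g}_2$ with $n=7$. In ${\rm Sym}^{n-1}$, each nonzero nilpotent element of $\mathfrak{sl}_2$ has a single Jordan block. Since $V_\chi$ is orthogonal and $n>7$, Lemma \ref{LemNilpotent} forces $H=\SO(V_\chi)$.

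Suppose the neutral component for the direct sum is smaller than the product. By Goursat's lemma, its Lie algebra projects onto the graph of an isomorphism $\mathfrak{so}(V_\chi)\cong\mathfrak{so}(V_{\chi'})$ for two distinct factors. As $n$ is odd, this isomorphism is induced by a linear isomorphism $V_\chi\cong V_{\chi'}$, unique up to a scalar. So geometrically $V_{\chi'}\cong V_\chi\otimes\eta$ for a character $\eta$, and $\eta^2=1$ because both sheaves are orthogonal.

The determinant of $V_\lambda$ over $F_\lambda$ takes values in $\pm1$, so $\det V_\chi=\det V_{\chi'}$. Thus $\eta^n=1$ as well, and $\eta=1$. This contradicts Lemma \ref{LemIrreducible}.
\end{proof}

\subsection{Monodromy at $p$}

Suppose now that $\ell=p$. The cover $\pi_g$ is a double cover branched at $\infty$ and $g^{-1}(0)$, followed by an Artin--Schreier cover branched over $g^{-1}(0)$. By Lemma \ref{LemOrdinary}, we may shrink $U$ so that every $Y_g$ is ordinary, with constant Hodge numbers.

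By the proof of Lemma \ref{LemLattice}, the crystalline cohomology of the fibers is torsion-free and vanishes in odd degrees. So $R^2f_{{\rm crys}*}\OO$ is a locally free $F$-crystal, whose formation commutes with base change. It is ordinary at each point. By \cite[Theorem 2.4.2]{Katz79} it has a slope filtration by subcrystals. The piece of slope $1$, after a Tate twist, corresponds to a lisse $\Z_p$-sheaf on $U$ with stalks $H_p(Y_g)$. From this sheaf we define a lisse $F_p$-sheaf $V_p$ just as we defined $V_\lambda$. (Here $F_p$ means $F\otimes\Q_p$.)

Let $M$ be the summand of the convergent $F$-isocrystal $R^2f_{{\rm crys}*}\OO\otimes\Q(1)$ cut out by the same projector. Its slopes lie in $\{-1,0,1\}$, and $V_p$ corresponds to the graded piece of slope $0$. The projector is given by an algebraic correspondence. By \cite{KM}, the characteristic polynomials of Frobenius on $M$ and on $V_\lambda$ (as a $\Q_\lambda$-sheaf) therefore agree at all closed points.

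The \emph{monodromy group} of an $F$-isocrystal means here the Tannaka group of the underlying isocrystal. We need four results, valid over a smooth geometrically connected variety over a finite field.
\begin{enumerate}
\item The higher direct images of a smooth projective morphism come from overconvergent $F$-isocrystals \cite{Laz,Amb}. So do their direct summands, because the functor from overconvergent to convergent $F$-isocrystals is fully faithful \cite{Ked}.
\item If a pure overconvergent $F$-isocrystal and a lisse $\Q_\lambda$-sheaf have the same characteristic polynomials at closed points, then their geometric monodromy groups have the same dimension \cite{DA20}.
\item If an overconvergent $F$-isocrystal has constant slopes, then the monodromy group of the associated convergent object is the stabilizer of the slope filtration in the overconvergent monodromy group \cite[Theorem 1.1.1]{DA23}.
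\item After extension of scalars, the monodromy group of a convergent unit-root $F$-isocrystal is the Zariski closure of the geometric monodromy of the corresponding lisse $\Q_p$-sheaf \cite[\S3]{Crew}.
\end{enumerate}

\begin{prop}\label{PropP}
The sheaf $V_p$ has odd rank over $F_p$. The Zariski closure over $\Q_p$ of its geometric monodromy contains ${\rm Res}_{F_p/\Q_p}\SO(V_p)$.
\end{prop}

\begin{proof}
By (1), $M$ comes from an overconvergent $F$-isocrystal $M^\dagger$, and the action of $F$ and the cup product extend to $M^\dagger$. Over an algebraically closed coefficient field, a fiber of $M^\dagger$ is an orthogonal sum $\bigoplus_\chi M_\chi$. Each $M_\chi$ has dimension $n$, since $p$ is totally ramified in $F$. The monodromy group of $M^\dagger$ lies in $\prod_\chi{\rm O}(M_\chi)$. By (2) and Proposition \ref{PropLambda}, it contains $\prod_\chi\SO(M_\chi)$.

On $M_\chi$ the slope filtration has the form $I_\chi\subset I_\chi^\perp\subset M_\chi$, with $I_\chi$ isotropic. The quotient $I_\chi^\perp/I_\chi$ has odd dimension, and the stabilizer of $I_\chi$ in $\SO(M_\chi)$ maps onto $\SO(I_\chi^\perp/I_\chi)$. Now apply (3) and (4).
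\end{proof}

We can now treat all $\ell$ together. Let $V$ be the stalk of $V_\ell$ at a point $g_0\in U(k)$.

\begin{cor}\label{CorOpen}
The space $V$ is a nondegenerate quadratic space of odd dimension over $F_\ell$. The image of $\pi_1(U,g_0)$ in ${\rm O}(V)$ contains an open subgroup of $\SO(V)$.
\end{cor}

\begin{proof}
The image is a compact $\ell$-adic Lie group. Let $\mathfrak{h}$ be its Lie algebra. By Proposition \ref{PropLambda} or Proposition \ref{PropP}, the algebraic hull of $\mathfrak{h}$ over $\Q_\ell$ is $\mathfrak{so}(V)$. A linear Lie algebra has the same derived algebra as its algebraic hull, and $\mathfrak{so}(V)$ is perfect. So $\mathfrak{h}=\mathfrak{so}(V)$.
\end{proof}

\section{Heegner points and rational multisections}\label{sec:heegner}

\subsection{The axis of Frobenius is algebraic}

We use the Gross--Zagier formula through the following consequence.

\begin{thm}[Qiu \cite{Qiu}]\label{ThmGZ}
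Let $E$ be a nonisotrivial elliptic curve over a global function field $K_0$. Let $L/K_0$ be a dihedral extension, and let $\rho$ be an irreducible two-dimensional complex representation of its Galois group. If $L(E,\rho,s)$ has a simple zero at $s=1$, then $\rho$ occurs in $E(L)\otimes\C$.
\end{thm}

Here is how this follows from the formula in \cite{Qiu}, which holds in every characteristic. The representation $\rho$ is induced from a character $\chi$ of a quadratic extension of $K_0$, and $\chi$ is trivial on the ideles of $K_0$. The sign of the functional equation is $-1$. So the theorem of Tunnell and Saito selects an incoherent quaternion algebra on which the local toric periods are nonzero. The formula expresses the height of the $\chi$-component of a Heegner point as a nonzero multiple of $L'(E,\rho,1)$.

Keep the notation of \S\ref{sec:monodromy}. For $g\in U(k)$, let $\Fr_g$ be the Frobenius of its field of definition $\F_Q$ over $\F_q$.

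\begin{lm}\label{LemAxis}
Suppose that $1$ is a simple root of the characteristic polynomial of $\Fr_g$ on the $F_\ell$-vector space $(V_\ell)_g$. Then the line fixed by $\Fr_g$ is contained in $\Pic Y_g\otimes\Q_\ell$.
\end{lm}

\begin{proof}
We first check that $1$ is a simple root on $(V_\lambda)_g$ over $F_\lambda$. There is nothing to prove unless $\ell=p$. In that case the eigenvalues on the graded pieces of $M_g$ of nonzero slope are not $p$-adic units, so the eigenvalue $1$ has multiplicity $[F:\Q]$ on $M_g$. It has the same multiplicity on the $\Q_\lambda$-vector space $(V_\lambda)_g$. Its generalized eigenspace is therefore a line over $F_\lambda$.

Now $\pi_g$ defines a dihedral extension $L=\F_Q(u)$ of $\F_Q(t)$, and
\[
L(E,\rho_\chi,s)=\det\bigl(1-Q^{1-s}\Fr_g\mid(V_\chi)_g\bigr)
\]
has a simple zero at $s=1$. By Theorem \ref{ThmGZ}, the $F$-vector space $e(E(L)\otimes\Q)$ is nonzero.

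Send a point of $E(L)$ to the projection of its section onto the orthogonal complement of the trivial classes. This gives an injective $D$-equivariant homomorphism $E(L)\otimes\Q\to\Pic Y_g\otimes\Q$ \cite{SS}, whose image is fixed by $\Fr_g$. So the $\Q_\ell$-span of the image of $e(E(L)\otimes\Q)$ is a nonzero $F_\ell$-subspace of the fixed line. It must be the whole line.
\end{proof}

\subsection{Killing a class of prime order}

\begin{prop}\label{PropKill}
Let $J$ and $\ell$ be as in \S\ref{sec:monodromy}, and let $\alpha\in\Br(J)[\ell]$. There exists $g\in U(k)$ such that $\alpha$ pulls back to zero in $\Br(Y_g)$, and such that $Y_g\to R$ has a section of infinite order.
\end{prop}

\begin{proof}
Lift $\alpha$ to $v\in H^2(J,\mu_\ell)$ by \eqref{EqKummer}. After adding a multiple of the zero section, we may assume $v\cdot\Phi=0$. Enlarge $\F_q$ so that $v$ is Galois-invariant. The pullbacks $v_g\in H_\ell(Y_g)/\ell$ then form a section over $U$ of the corresponding lisse sheaf.

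We claim that there is a $\tau$-invariant $x\in H_\ell(Y_{g_0})$ with $\Nm x\equiv v_{g_0}\pmod\ell$. If $\ell$ is odd, apply Lemma \ref{LemNorm} to the cover $R\to R/Z$ and to the base change of $J$ to $R/Z$. (When $\ell=p$, that base change is ordinary by Lemma \ref{LemOrdinary}(1), provided $g_0$ is general, as we may assume.) Then replace $x$ by $(x+\tau x)/2$.

If $\ell=2$, apply Lemma \ref{LemNorm} instead to the double cover $R/\langle\tau\rangle\to R/\langle Z,\tau\rangle$, and pull the resulting class back to $Y_{g_0}$. In either case the cover is unramified over $\infty$, so the fibers over its branch points are smooth. This proves the claim.

Put $\nu=\Nm x-\ell x$. Then
\[
e\nu=\nu,\qquad \nu\equiv v_{g_0}\pmod\ell.
\]
Write $\nu=\nu_0+\nu_1$, where $\nu_0$ is a $\Q_\ell$-linear combination of trivial classes and $\nu_1\in V$. Consider the open subset
\[
\mathcal{N}=\nu_1+\bigl(V\cap\ell H_\ell(Y_{g_0})\bigr)\subset V.
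\]
Let $\Omega$ be the set of $\gamma\in\SO(V)$ for which $1$ is a simple root of the characteristic polynomial, and whose fixed line meets $\mathcal{N}$. Since $\dim V$ is odd, each element of $\SO(V)$ has $1$ as an eigenvalue. Simplicity of this eigenvalue is an open condition, and where it holds the fixed line varies continuously. So $\Omega$ is open in $\SO(V)$.

Moreover $\Omega$ meets every open subgroup of $\SO(V)$. To see this, choose a nonisotropic vector $y\in\mathcal{N}$. The space $y^\perp$ has even dimension, so the elements of $\SO(y^\perp)$ without the eigenvalue $1$ form a dense Zariski open set. There are such elements arbitrarily close to the identity. Extended so as to fix $y$, they lie in $\Omega$.

By Corollary \ref{CorOpen}, the preimage of $\Omega$ in $\pi_1(U,g_0)$ is open and nonempty. By the Chebotarev theorem there is a point $g\in U(k)$, and an \'etale path from $g_0$ to $g$, for which $\Fr_g\in\Omega$. Use this path to identify $H_\ell(Y_{g_0})$ with $H_\ell(Y_g)$. The identification takes $v_{g_0}$ to $v_g$, and it preserves the span of the trivial classes.

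Let $\nu_1'\in\mathcal{N}$ be fixed by $\Fr_g$, and put $\nu'=\nu_0+\nu_1'$. Then $\nu'\in H_\ell(Y_g)$ and $\nu'\equiv v_g\pmod\ell$. By Lemma \ref{LemAxis}, $\nu'$ lies in $\Pic Y_g\otimes\Q_\ell$. By Lemma \ref{LemLattice}, it lies in $\Pic Y_g\otimes\Z_\ell$. Thus $v_g$ is the class of a divisor, and $\alpha$ dies in $\Br(Y_g)$. A section of infinite order was produced in the proof of Lemma \ref{LemAxis}.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{prop}\label{PropSha}
Let $E/K$ be a nonisotrivial elliptic curve with minimal model $J$, and let $\alpha\in\Sha(E/K)$. Assume that the order of $\alpha$ is prime to $p$, or that $p$ is odd and $J$ is ordinary. Then there is a finite separable extension $K'\cong k(u)$ of $K$ which kills $\alpha$, and for which $E(K')$ has positive rank.
\end{prop}

\begin{proof}
Suppose $\alpha\neq0$. Let $\ell=p$ if $p$ divides the order of $\alpha$. Otherwise let $\ell$ be any prime factor of that order. Apply Lemma \ref{LemPrepare}, and then apply Proposition \ref{PropKill} to a multiple of $\alpha$ of order $\ell$. We obtain a rational extension over which $\alpha$ has smaller order and is still locally trivial everywhere.

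When $\ell=p$, the new surface is again ordinary, by our choice of $U$. So the hypothesis persists, and by induction $\alpha$ dies in a rational extension. A last application of Lemma \ref{LemPrepare} and Proposition \ref{PropKill}, with $\alpha=0$ and any $\ell\neq p$, gives a point of infinite order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
The generic fiber of $X$ defines a class $\alpha\in\Sha(E/K)$, whose order divides the index. Let $K'$ be as in Proposition \ref{PropSha}, and let $Y\to\P^1$ be the minimal model of $E$ over $K'$. A trivialization of the torsor over $K'$ gives a generically finite dominant rational map $Y\dashrightarrow X$, lying over the cover of the base. The surface $Y$ has infinitely many sections. Their images include infinitely many rational multisections of $X$, and these are Zariski dense.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmOrbifold}]
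Each $m_i$ divides the index, and so is prime to $p$. Let $b_i\in B$ be the point below the $i$th multiple fiber. Only finitely many rational curves lie in fibers, so (1) implies (2).

Assume (2). The normalization of a rational multisection is a line $\P^1$ which dominates $B$, so $B\cong\P^1$. All ramification indices of $\P^1\to B$ over $b_i$ are divisible by $m_i$. As $p\nmid m_i$, the same is true of the separable part of this map. If that part has degree $d$, the Riemann--Hurwitz formula gives
\[
2d-2\geq d\sum_i(1-1/m_i),
\]
which proves (3).

Assume (3). Either $r\leq2$, or the multiplicities are $(2,2,m_3)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. In each case there is a Galois cover $\P^1\to B$ whose ramification index over $b_i$ is divisible by $m_i$. Its group is respectively cyclic, dihedral, $A_4$, $S_4$ or $A_5$. The order of this group is prime to $p$, so the cover exists over $k$.

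The $i$th multiple fiber has a component of multiplicity exactly $m_i$. A branch transverse to that component gives a point of the generic fiber over an extension of degree $m_i$ of the local field at $b_i$. This extension is tame, so it is the only one of its degree. Our cover therefore makes the torsor locally trivial everywhere. Its class has order prime to $p$, so Proposition \ref{PropSha} applies. We obtain (1) as in the proof of Theorem \ref{ThmMain}.
\end{proof}

\end{document}
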